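\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A local criterion for boundary universality]{A local criterion for the boundary universality of Carleman polynomials and other planar orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Christoffel--Darboux kernels $K_n$ of an arbitrary compactly supported measure in the plane, near a point of the outer boundary of its support. If the point can be touched from outside by a disk, we prove that the rescaled kernels converge to the hard edge kernel if and only if the blow-ups of the measure converge to area measure on a half-plane. Likewise, they converge to the sine kernel if and only if the blow-ups converge to length on a line. No global regularity is assumed. The disk can be traded for a first order condition at the point, and the method also covers corners and power weights. For the Carleman polynomials of an arbitrary Jordan domain, we obtain universality at every point $\xi$ where the boundary has a tangent, and $K_n(\xi,\xi)\sim n^2|\phi'(\xi)|^2/2$ at almost every such point, $\phi$ being the exterior conformal map. We also obtain the sine kernel almost everywhere on the absolutely continuous part of any measure on any rectifiable Jordan curve or arc. Local results of this kind were known on the line and the circle, where they rest on recurrence relations. Our proof uses instead that polynomials can be divided by their linear factors.
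\end{abstract}
\maketitle

\section{Introduction and new results}

The asymptotic theory of polynomials orthogonal over a plane region begins with Car\-le\-man \cite{Carleman}, who considered area measure on the interior of an analytic Jordan curve. It has since been carried over to curves and weights of finite smoothness \cite{Suetin,Hubner} and to curves with corners \cite{Sty,BS,MW}.

We begin with some notation. We write $\D_r:=\{z:|z|<r\}$ and $dA:=\pi^{-1}dxdy$. Throughout, $\mu$ is a finite positive Borel measure on $\C$ whose support is compact and infinite, and $\Omega$ is the unbounded component of $\C\setminus\supp\mu$. We denote by $p_n$ the orthonormal polynomials of $\mu$, and by
\[
K_n(z,w):=\sum_{k=0}^np_k(z)\overline{p_k(w)}
\]
the reproducing kernel in $L^2(\mu)$ of the space $\Pol_n$ of polynomials of degree at most $n$.

Let $G$ be the interior of a Jordan curve $L$, and let $\phi$ map the exterior of $L$ conformally onto $|w|>1$, with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. When $\mu=A|_G$, the $p_n$ are the Carleman (or Bergman) polynomials of $G$. If $L$ is analytic, then
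\begin{equation}\label{carleman}
p_n(z)=\sqrt{n+1}\,\phi'(z)\phi(z)^n(1+o(1))
\end{equation}
on a neighborhood of the closed exterior of $L$. Deeper inside $G$, the behavior of $p_n$ is governed by the analytic continuation of the conformal maps \cite{DM}. Dragnev, Mi\~na-D\'{\i}az and Northington \cite{DMN} showed how sensitive it is to the shape of $L$: for a simple variant of the ellipse, the normalized $p_n$ have a continuum of limit functions.

On the curve, the shape drops out. If $\xi\in L$ has outer unit normal $\nn$, and $\tau_n=n|\phi'(\xi)|$, then summing (\ref{carleman}) gives
\begin{equation}\label{christoffel}
\lim_{n\to\infty}\frac{K_n(\xi,\xi)}{n^2}=\frac{|\phi'(\xi)|^2}{2},
\end{equation}
\begin{equation}\label{edge}
\lim_{n\to\infty}\frac{K_n(\xi+\nn z/\tau_n,\,\xi+\nn w/\tau_n)}{K_n(\xi,\xi)}=2\int_0^1te^{t(z+\overline w)}dt .
\end{equation}
Lubinsky \cite{Lub10} proved the universality limit (\ref{edge}) for regular measures on analytic domains, Totik \cite{Totik} extended (\ref{christoffel}) to finite unions of $C^2$ domains and curves, and Sinclair and Yattselev \cite{SY} treated sufficiently smooth curves with potential theoretic weights. For measures on a smooth contour, see \cite{LL}, and for hard edges in an external field, see \cite{CW}. These results require a boundary that is more than $C^1$, together with a global hypothesis on the measure. To our knowledge, (\ref{edge}) has not been established even for area measure on a general $C^1$ domain or a general convex domain.

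Much more is known on the real line. Eichinger, Luki\'c and Simanek \cite{ELS} showed that a condition at one point suffices for universality at that point, and Eichinger, Luki\'c and Woracek \cite{ELW} found that the necessary and sufficient condition is one on the tangent measures of $\mu$. Their proofs use canonical systems, and so ultimately the three-term recurrence, which planar orthogonal polynomials in general lack. The purpose of this paper is to prove such a criterion in the plane.

After a translation and a rotation, we may take $\xi=0\in\supp\mu$ and $\nn=1$. For $\beta\geq0$, set
\[
\mathbb K_\beta(z,w):=(\beta+1)\int_0^1t^\beta e^{t(z+\overline w)}dt .
\]
For $\beta>0$, we say that $\mu$ is \emph{$\beta$-universal} at $0$, with scale $\tau_n\to\infty$, if
\begin{equation}\label{universal}
\frac{K_n(z/\tau_n,w/\tau_n)}{K_n(0,0)}\to\mathbb K_\beta(z,w)
\end{equation}
locally uniformly on $\C^2$. For $\beta=0$, we allow the left-hand side to be multiplied by $e^{\theta_n(z+\overline w)}$ for some numbers $\theta_n\in[0,1]$. This is needed because $\mathbb K_0$ is the sine kernel only up to such a factor; for instance, $\theta_n=0$ for arclength on a circle and $\theta_n=1/2$ on a segment. Applying $\partial_z\partial_{\overline w}\log$ to (\ref{universal}) shows that the scale is unique up to a factor $1+o(1)$.

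The blow-ups of $\mu$ at $0$ are the measures
\[
\mu_r(E):=\mu(rE)/\mu(\D_r),\qquad r>0 .
\]
Convergence of measures is always understood against compactly supported continuous functions. For $\beta>0$, let $\nu_\beta$ be a multiple of $|x|^{\beta-1}dxdy$ on the half-plane $x<0$, and let $\nu_0$ be a multiple of length on the imaginary axis, normalized in each case by $\nu_\beta(\D_1)=1$.

The tangent measure alone cannot decide universality. At the inner boundary of an annulus with area measure, $\mu_r\to\nu_1$, yet the kernels $K_n$ stay bounded nearby and (\ref{universal}) fails. The point must be visible from infinity, in a sense that we now define. An open sector with vertex $0$ is \emph{void} if each of its compact subsets is disjoint from $\supp\mu_r$ for all small $r$. It is \emph{solid} if for each compact subset $E$ and each $\delta>0$ there is $c>0$ such that, for all small $r$, the derivative $d\mu_r/dA$ is at least $c$ on $E$ outside a set of area less than $\delta$. We call the point $0$ \emph{exposed} if one of the following holds:
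\begin{enumerate}
\item[(A)] $0$ lies on the boundary of an open disk contained in $\Omega$;
\item[(B)] finitely many rays from $0$ divide the plane into sectors, each of them void or solid, and the bisector of at least one void sector lies in $\Omega$ near $0$.
\end{enumerate}
Condition (A) concerns only the support. It holds, for example, at every point of $\supp\mu$ on the boundary of its convex hull.

\begin{theorem}\label{main}
Let $\beta\geq0$, and let $0$ be an exposed point of $\mu$. Then $\mu$ is $\beta$-universal at $0$ if and only if $\mu_r\to\nu_\beta$ as $r\to0$. In that case,
\begin{equation}\label{scale}
\lim_{n\to\infty}K_n(0,0)\,\mu(\D_{1/\tau_n})=\frac1{4\,\Gamma\big(\frac{\beta+3}2\big)^2}.
\end{equation}
The ``only if'' part holds at every point of $\supp\mu$, exposed or not.
\end{theorem}

We return to Carleman polynomials. We call $\xi\in L$ a \emph{tangent point}, with outer normal $\nn$, if for every $\alpha<\pi/2$ and all sufficiently small $z\neq0$ with $|\arg z|\leq\alpha$, we have $\xi-\nn z\in G$ and $\xi+\nn z\notin\overline G$. ``Almost every'' refers to one-dimensional Hausdorff measure. Almost every point of a rectifiable Jordan curve is a tangent point. For any Jordan curve, $\phi'$ has a finite nonzero nontangential limit $\phi'(\xi)$ at almost every tangent point, by McMillan's theorems \cite[Chapter 6]{Pom}.

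\begin{theorem}\label{domains}
Let $G$ be the interior of an arbitrary Jordan curve, and let $d\mu=WdA$ on $G$, where $W$ is measurable and lies between two positive constants. Let $T$ be the set of tangent points $\xi$ at which $W$ has a nontangential limit $W(\xi)$.
\begin{enumerate}
\item[(a)] At every $\xi\in T$, the limit (\ref{edge}) holds locally uniformly on $\C^2$, with $\tau_n=\sqrt{2W(\xi)K_n(\xi,\xi)}$.
\item[(b)] At almost every $\xi\in T$, it holds with $\tau_n=n|\phi'(\xi)|$. Moreover,
\[
\lim_{n\to\infty}\frac{K_n(\xi,\xi)}{n^2}=\frac{|\phi'(\xi)|^2}{2W(\xi)},
\]
and for every $z\in\C$,
\begin{equation}\label{mean}
\sum_{k=0}^n\left|p_k\Big(\xi+\frac{\nn z}{n|\phi'(\xi)|}\Big)-p_k(\xi)e^{kz/n}\right|^2=o(n^2).
\end{equation}
\end{enumerate}
\end{theorem}

By (\ref{mean}), the polynomials have near $\xi$, in the mean, the profile predicted by (\ref{carleman}). We make no claim about every individual degree. Our next result concerns measures carried by the curve itself. For the circle, its part (b) is a case of the theorem of M\'at\'e, Nevai and Totik \cite{MNT}.

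\begin{theorem}\label{curves}
Let $d\mu=W|dz|+d\mu_s$, with $\mu_s$ singular, be any measure on a rectifiable Jordan curve or arc $L$.
\begin{enumerate}
\item[(a)] At almost every $\xi\in L$ with $W(\xi)>0$, the measure $\mu$ is $0$-universal, with $\tau_n=2\pi W(\xi)K_n(\xi,\xi)$.
\item[(b)] If $L$ is a closed curve and $1/W$ is integrable, then at almost every $\xi\in L$ we can take $\theta_n=0$, and $K_n(\xi,\xi)/n\to|\phi'(\xi)|/(2\pi W(\xi))$.
\end{enumerate}
\end{theorem}

Flatness plays no special role in the argument. For $\rho>1/2$, let
\[
V_\rho:=\{z\neq0:|\arg z|<\pi/(2\rho)\},\qquad S_\rho:=\C\setminus V_\rho .
\]
A \emph{sector measure} is a measure $\nu$ on $S_\rho$ such that $\nu(\D_1)=1$, $\nu(tE)=t^d\nu(E)$ for some $d>0$ and all $t>0$, and $d\nu\geq c\dist(z,V_\rho)^k\,dA$ on $S_\rho\cap\D_1$ for some $c,k>0$. Examples are $\nu_\beta$ with $\beta>0$, and normalized area on any sector. For $s\geq0$, let $PW_s(\nu)$ be the space of entire functions $F\in L^2(\nu)$ of finite order such that
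\begin{equation}\label{type}
\limsup_{t\to+\infty}t^{-\rho}\log|F(tz)|\leq s\,\Re(z^\rho),\qquad z\in V_\rho,
\end{equation}
with the norm of $L^2(\nu)$.

\begin{theorem}\label{corners}
Let $0$ be an exposed point of $\mu$, and suppose that $\mu_r$ converges as $r\to0$ to a sector measure $\nu$. Then $PW_1(\nu)$ is a Hilbert space with a reproducing kernel $K_\nu$, we have $K_\nu(0,0)>0$, and there are numbers $\tau_n\to\infty$ such that
\[
\mu(\D_{1/\tau_n})K_n(z/\tau_n,w/\tau_n)\to K_\nu(z,w)
\]
locally uniformly on $\C^2$.
\end{theorem}

\begin{remark}
The kernel $K_n$ is the correlation kernel of the Coulomb gas of $n+1$ points with law proportional to $\prod_{i<j}|z_i-z_j|^2\prod_id\mu(z_i)$. Thus Theorem \ref{domains}(a) says that at any tangent point of any Jordan domain, this gas has the same local limit as the eigenvalues of truncated unitary matrices at the unit circle \cite{ZS}. Theorem \ref{curves}(a) gives the sine process on any rectifiable curve.
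\end{remark}

\begin{remark}
The strategy of passing to a limit space of entire functions and then identifying it is due to Lubinsky \cite{Lub08}; see also \cite{ALS} and, in the plane, \cite{CW}. The duality argument in Lemma \ref{member} is adapted from de Branges' proof of his ordering theorem \cite{dB}, which was applied to planar measures in \cite{ABBH}. The ingredients that we add are a normality theorem needing only local information (Proposition \ref{doubling}) and the use of an auxiliary kernel whose limit spaces contain the constants and are closed under difference quotients.
\end{remark}

In Section \ref{growth} we bound the growth of the rescaled kernels. Section \ref{aux} contains the lemmas needed to identify their limits, and the four theorems are proved in Section \ref{proofs}.

\section{Growth of the rescaled kernels}\label{growth}

In this section, $0$ is an exposed point, and we assume that for some integer $N\geq1$,
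\begin{equation}\label{mudoubling}
\mu(\D_{2r})\leq2^N\mu(\D_r),\qquad r>0 .
\end{equation}
Such an $N$ exists whenever $\mu_r$ converges to $\nu_0$ or to a sector measure. Notice that (\ref{mudoubling}) gives $\mu(\D_r)\geq cr^N$ for $r\leq1$. The letters $c$, $C$ denote positive constants independent of $n$ and $r$.

The kernel of $\Pol_n$ in $L^2(\mu_r)$ is
\[
K_{n,r}(z,w)=\mu(\D_r)K_n(rz,rw).
\]
We shall also use the kernel $J_{n,r}$ of $\Pol_n$ in $L^2(\sigma_r)$, where
\[
d\sigma_r:=(1+|z|)^{-2N}d\mu_r .
\]
By (\ref{mudoubling}), the masses of the measures $\sigma_r$ are bounded by some $C_0\geq1$. Hence
\[
J_{n,r}(z,z)\geq\max\{K_{n,r}(z,z),1/C_0\},\qquad u_{n,r}(z):=\log\big(eC_0J_{n,r}(z,z)\big)\geq1 .
\]
For every polynomial $q\neq0$, the ratio of $\int|q(2z)|^2d\sigma_{2r}$ to $\int|q|^2d\sigma_r$ lies between $2^{-N}$ and $2^{2N}$, so that
\begin{equation}\label{twoscales}
|u_{n,2r}(z)-u_{n,r}(2z)|\leq2N,\qquad z\in\C .
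\end{equation}

\begin{lemma}\label{laplacian}
The function $u_{n,r}$ is subharmonic in $\C$, and
\[
\Delta u_{n,r}(w)\leq4\dist(w,\supp\mu_r)^{-2}.
\]
\end{lemma}
\begin{proof}
If $k$ is the kernel of a Hilbert space of entire functions and $k(w,w)>0$, then
\begin{equation}\label{curvature}
\Delta\log k(w,w)=\frac{4}{k(w,w)}\sup\{|F'(w)|^2:\|F\|\leq1,\ F(w)=0\},
\end{equation}
as one sees from an orthonormal basis in which every member but the first vanishes at $w$. If $q\in\Pol_n$ has norm at most $1$ in $L^2(\sigma_r)$ and $q(w)=0$, then $q(z)/(z-w)$ belongs to $\Pol_n$, has norm at most $1/\dist(w,\supp\mu_r)$, and takes the value $q'(w)$ at $w$. Therefore $|q'(w)|^2\leq J_{n,r}(w,w)\dist(w,\supp\mu_r)^{-2}$.
\end{proof}

We shall use Harnack's inequality in the following form, obtained from the usual one by subtracting a logarithmic potential. If $u\geq0$ and $|\Delta u|\leq B$ on a domain $D$, and $E\subset D$ is compact, then
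\begin{equation}\label{harnack}
\max_Eu\leq C(D,E)\big(\min_Eu+B\big).
\end{equation}

\begin{lemma}\label{barrier}
Let $\psi$ be analytic and univalent in $1<|w|<\infty$, with image disjoint from $\supp\mu$. Let $0<r<\log2$ and $U(w):=u_{n,r}(\psi(w)/r)$. Then
\[
U(w)\geq\frac{\log|w|-r}{\log2}\min_{|v|=2}U(v)-256\log\frac{\log|w|}r,\qquad e^r\leq|w|\leq2 .
\]
\end{lemma}
\begin{proof}
Koebe's theorem gives $\dist(\psi(w),\supp\mu)\geq(|w|-1)|\psi'(w)|/4$, so $\Delta U\leq64(|w|-1)^{-2}$ by Lemma \ref{laplacian}. For $1<|w|\leq2$,
\[
\Delta\log\log|w|=-(|w|\log|w|)^{-2}\leq-\tfrac14(|w|-1)^{-2}.
\]
Thus the left-hand side minus the right-hand side is superharmonic in the annulus. It is nonnegative on both boundary circles.
\end{proof}

\begin{proposition}\label{doubling}
Let $M_n(r):=\max_{|z|\leq1}u_{n,r}(z)$. There are $r_0>0$ and $C$ such that
\[
M_n(2r)\leq CM_n(r),\qquad n\geq0,\quad 0<r\leq r_0 .
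\]
\end{proposition}
\begin{proof}
We drop the index $n$. In case (A), we rotate so that the disk is $|z-\gamma|<\gamma$, with $\gamma>0$. The right half-plane is then void, and we regard it as the only void sector. In both cases, let $a_1,\dots,a_l$ be the unit vectors bisecting the void sectors, with $ra_1\in\Omega$ for all small $r$, and put
\[
m(r):=\max_iu_r(a_i),\qquad 1\leq m(r)\leq M(r).
\]
By Lemma \ref{laplacian} and (\ref{harnack}), for every compact subset $E$ of the union of the void sectors,
\begin{equation}\label{voidbound}
\max_Eu_r\leq C_E\,m(r),\qquad 0<r\leq r_E .
\end{equation}
Together with (\ref{twoscales}), this gives a constant $C_1$ such that for all small $r$,
\begin{equation}\label{mdoubling}
m(2r)\leq C_1m(r).
\end{equation}
It therefore suffices to show that $M(r)/m(r)$ is bounded for small $r$, uniformly in $n$.

\emph{Step 1. In case (A), the bound (\ref{voidbound}) also holds for compact subsets of the left half-plane.}
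Let $q\in\Pol_n$, and form $q^\sharp$ by replacing each factor $z-z_k$ of $q$ with $|z_k|<1$ by $1-\overline z_kz$. Then $|q^\sharp|\leq|q|$ on $|z|\geq1$, and $|z|^n|q(1/\overline z)|\leq|q^\sharp(z)|$ for $0<|z|<1$. Consequently, the kernel $k$ of $\Pol_n$ for any measure on $|z|\geq1$ satisfies $k(1/\overline z,1/\overline z)\leq|z|^{-2n}k(z,z)$. After an affine change of variable, we apply this to $\sigma_r$ and the disk $|z-\gamma/r|<\gamma/r$. For small $r$, the reflection in this disk of a compact subset $E$ of the left half-plane stays in a fixed compact subset of the right half-plane. Hence
\[
\max_Eu_r\leq C\,m(r)+Cnr .
\]
It remains to see that $nr\leq Cm(r)$. We may assume that $nr\geq1$, so that $n$ is large. By Runge's theorem, some polynomial has modulus at most $1$ on $\supp\mu$ and at least $2$ on $|\zeta-\gamma|\leq\gamma/2$. Its powers show that $K_n(\zeta,\zeta)\geq e^{cn}$ on this disk. Since $\mu(\D_r)\geq cn^{-N}$, we get $u_r(\zeta/r)\geq cn$ there. Lemma \ref{barrier}, with $\psi(w)=\gamma+\gamma/w$ and $w=-e^{2r}$, now gives $u_r(x)\geq cnr-C$ at the point $x=\gamma(1-e^{-2r})/r\in[\gamma,2\gamma]$. By (\ref{voidbound}), $nr\leq Cm(r)$.

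\emph{Step 2. For every $\delta>0$ there is $C_\delta$ such that for all small $r$,}
\begin{equation}\label{iteration}
M(r)\leq\delta M(2r)+C_\delta\,m(r).
\end{equation}
Let $|z|\leq1$, and let $q\in\Pol_n$ have norm $1$ in $L^2(\sigma_r)$ and satisfy $|q(z)|^2=J_{n,r}(z,z)$. By subharmonicity,
\[
u_r(z)\leq C+\int_{\D_2}\log^+|q|^2dA,\qquad\text{while}\quad\log^+|q|^2\leq\min\{u_r,|q|^2\}.
\]
Choose a compact set $E\subset\D_2$ with $A(\D_2\setminus E)<\delta/2$ that avoids the dividing rays (the imaginary axis, in case (A)). In case (A), the integral over $E$ is at most $C_\delta m(r)$, by (\ref{voidbound}) and Step 1. In case (B), the same is true for the part of $E$ in the void sectors. On the part in the solid sectors, $d\sigma_r/dA\geq c_\delta$ outside a set of area less than $\delta/2$, and the integral of $|q|^2$ over the points where this inequality holds is at most $1/c_\delta$. What remains of $\D_2$ has area less than $\delta$, and there $u_r\leq M(2r)+2N$ by (\ref{twoscales}). This proves (\ref{iteration}).

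\emph{Step 3.} Fix $\delta=1/(2C_1)$. Take $r_0$ so small that (\ref{mdoubling}) and (\ref{iteration}) hold for $r\leq r_0$, and $ra_1\in\Omega$ for $0<r\leq2r_0$. Then
\begin{equation}\label{contraction}
\frac{M(r)}{m(r)}\leq\frac12\,\frac{M(2r)}{m(2r)}+C_\delta,\qquad 0<r\leq r_0 .
\end{equation}
For $r_0\leq r\leq2r_0$, apply (\ref{harnack}) to $\zeta\mapsto u_r(\zeta/r)$ on a relatively compact subdomain of $\Omega$ containing the segment $[r_0a_1,2r_0a_1]$ and a large circle centered at $0$. By the maximum principle inside that circle, $M(r)\leq Cm(r)$ for these $r$. Iterating (\ref{contraction}), we find that $M/m$ is bounded on $(0,2r_0]$.
\end{proof}

\section{Auxiliary lemmas}\label{aux}

For a positive definite kernel $k$, we denote by $\Hs_k$ the Hilbert space that it reproduces, and by $\|\cdot\|_k$ the norm of that space. For a measure $\lambda$, we write $\|\cdot\|_\lambda$ for the norm of $L^2(\lambda)$.

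\begin{lemma}\label{limits}
Let $\lambda_j\to\lambda$ be measures, and suppose that the kernels $k_j$ of $\Pol_{n_j}$ in $L^2(\lambda_j)$ converge locally uniformly to $k$.
\begin{enumerate}
\item[(a)] We have $F\in\Hs_k$ and $\|F\|_k\leq B$ if and only if $F$ is a locally uniform limit of polynomials $q_j\in\Pol_{n_j}$ with $\limsup\|q_j\|_{\lambda_j}\leq B$. In particular, $\|F\|_\lambda\leq\|F\|_k$.
\item[(b)] If such $q_j$ can be chosen with $\lim_{R\to\infty}\limsup_j\int_{|z|>R}|q_j|^2d\lambda_j=0$, then $\|F\|_\lambda=\|F\|_k$.
\item[(c)] If $F$ is entire and $zF\in\Hs_k$, then $F\in\Hs_k$ and $\|F\|_\lambda=\|F\|_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Recall that $\|F\|_k\leq B$ exactly when $B^2k(z,w)-F(z)\overline{F(w)}$ is positive semidefinite. This condition passes to limits, which gives the ``if'' part of (a). Conversely, a finite sum $\sum c_ik(\cdot,w_i)$ is the limit of $\sum c_ik_j(\cdot,w_i)$, with convergence of norms. Such sums are dense in $\Hs_k$, and a diagonal argument applies. The last assertion of (a), as well as (b), follows because $\int\chi|q_j|^2d\lambda_j\to\int\chi|F|^2d\lambda$ for every continuous $\chi$ of compact support.

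For (c), let $F\neq0$, and let $q_j\to zF$ as in (a). By Hurwitz's theorem, $q_j$ has a zero $z_j\to0$. The polynomials $q_j/(z-z_j)$ converge to $F$, have bounded norms, and satisfy the condition in (b).
\end{proof}

For the remainder of this section, $0$ is exposed and $\mu_r\to\nu$ as $r\to0$, where $\nu$ is either a sector measure (the \emph{sector case}) or $\nu_0$ (the \emph{line case}, in which we put $\rho=1$). Let $S:=\supp\nu$, so that $\C\setminus S$ is either $V_\rho$ or the union of the two half-planes $\pm V_1$. The measures $\sigma_r$ converge to the finite measure $d\sigma:=(1+|z|)^{-2N}d\nu$.

We recall two consequences of the Phragm\'en--Lindel\"of principle for an entire function $F$ of finite order. If $F$ grows at most polynomially along each ray in a dense set of rays from $0$, then $F$ is a polynomial. If $F=O(e^{B|z|^\rho})$ along each of them, with $B>0$, then $F=O(e^{2B|z|^\rho})$ in $\C$. Both follow by selecting finitely many of the rays that cut the plane into sufficiently thin sectors.

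\begin{lemma}\label{liouville}
Let $F\in L^2(\sigma)$ be entire and of finite order.
\begin{enumerate}
\item[(a)] In the sector case, $F$ grows at most polynomially on $\{z:\dist(z,V_\rho)\geq\epsilon\}$, for every $\epsilon>0$.
\item[(b)] If $\limsup_{t\to+\infty}t^{-\rho}\log|F(tz)|\leq0$ for every $z\notin S$, then $F$ is a polynomial.
\end{enumerate}
\end{lemma}
\begin{proof}
By homogeneity, $d\sigma/dA$ is bounded below on $\{\dist(z,V_\rho)\geq\epsilon/2\}$ by a multiple of a negative power of $|z|$. Part (a) follows from the mean value inequality on disks of radius $\epsilon/2$.

Under the hypothesis of (b), we then have $F=O(e^{\epsilon|z|^\rho})$ in $\C$ for every $\epsilon>0$. In the sector case, $F$ has polynomial growth outside the translated sector $V_\rho-1$, by (a). This sector has opening $\pi/\rho$, so the Phragm\'en--Lindel\"of principle gives polynomial growth inside it as well. In the line case, let $P$ be the Taylor polynomial of $F$ at $0$ of degree $N-1$. Then $(F-P)/z^N$ has exponential type zero and is square integrable on the imaginary axis, so it vanishes by the Paley--Wiener theorem.
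\end{proof}

Suppose now that $r_j\to0$, and that $K_{n_j,r_j}\to K$ and $J_{n_j,r_j}\to J$ locally uniformly. By Lemma \ref{limits}(a), $\Hs_K\subset\Hs_J$. Let
\[
(R_wF)(z):=\frac{F(z)-F(w)}{z-w}.
\]
If $q_j\to F\in\Hs_J$ as in Lemma \ref{limits}(a), then $R_wq_j\to R_wF$. Since the masses of the measures $\sigma_r$ are bounded, the polynomials $R_wq_j$ have bounded norms and satisfy the condition of Lemma \ref{limits}(b), and so do finite linear combinations of such sequences. Therefore the closed subspace
\[
X:=\overline{\operatorname{span}}\,\{R_wF:F\in\Hs_J,\ w\in\C\}
\]
of $\Hs_J$ is well defined, and
\begin{equation}\label{isometry}
\|F\|_J=\|F\|_\sigma,\qquad F\in X .
\end{equation}
In particular, $X$ is also closed in $L^2(\sigma)$.

\begin{lemma}\label{meantype}
In the sector case, there is a number $s\geq0$ such that
\[
\lim_{t\to+\infty}t^{-\rho}\log J(tz,tz)=2s\,\Re(z^\rho),\qquad z\in V_\rho .
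\]
In the line case, there are numbers $s_\pm\geq0$ such that this limit equals $2s_\pm|\Re z|$ for $z\in\pm V_1$.
\end{lemma}
\begin{proof}
If $F\in\Hs_J$ vanishes at $w\notin S$, then by (\ref{isometry}),
\[
\|R_wF\|_J=\|R_wF\|_\sigma\leq\|F\|_\sigma/\dist(w,S)\leq\|F\|_J/\dist(w,S).
\]
By (\ref{curvature}), the nonnegative function $u(w):=\log(C_0J(w,w))$ satisfies $0\leq\Delta u\leq4\dist(w,S)^{-2}$. We consider $V_\rho$; the left half-plane in the line case is treated in the same way. Let $U(\zeta):=u(\zeta^{1/\rho})$ for $x=\Re\zeta>0$. By Koebe's theorem, $0\leq\Delta U\leq64/x^2$, so $U+64\log x$ is superharmonic and nonnegative on $x>1$. Define
\[
2s:=\inf_{x>1}\frac{U(\zeta)+64\log x}{x-1},\qquad H(\zeta):=U(\zeta)+64\log x-2s(x-1).
\]

The functions $U(t\zeta)/t$ are nonnegative, and their Laplacians tend to zero locally uniformly as $t\to\infty$. By (\ref{harnack}), every sequence $t\to\infty$ has a subsequence along which they converge locally uniformly, either to $+\infty$ or to a harmonic function $h\geq2sx$. Suppose that the limit is not $2sx$. Then it exceeds $2sx$ everywhere, so along the subsequence, $H\geq ct$ on the disk $|\zeta-2t|\leq t/2$. As $H$ is superharmonic and nonnegative on $x>1$, comparison with the Green function of this half-plane gives
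\[
H(\zeta)\geq c't\log\left|\frac{\zeta+2t-2}{\zeta-2t}\right|,\qquad x>1,\quad|\zeta-2t|\geq t/2 .
\]
Letting $t\to\infty$, we get $H(\zeta)\geq c'(x-1)$ on $x>1$, contrary to the definition of $s$.
\end{proof}

\begin{lemma}\label{member}
Let $F$ be entire and of finite order, and put $\Phi:=z^{N+2}F$. Suppose that $\Phi\in L^2(\sigma)$, and that $|\Phi(z)|^2=O(J(z,z))$ as $z\to\infty$ along each ray from $0$ in $\C\setminus S$. Then $F\in\Hs_K$ and $\|F\|_K=\|F\|_\nu$.
\end{lemma}
\begin{proof}
Let $P\in L^2(\sigma)$ be orthogonal to $X$. For $w\notin S$, set
\[
c(w):=\int\frac{\overline{P(z)}}{z-w}\,d\sigma(z).
\]
Since $P$ is orthogonal to $R_wJ(\cdot,w)$, we have
\[
J(w,w)c(w)=\int\frac{J(z,w)\overline{P(z)}}{z-w}\,d\sigma(z),\qquad\text{so that}\quad|c(w)|\leq\frac{\|P\|_\sigma}{\dist(w,S)\sqrt{J(w,w)}}.
\]
Now consider
\[
f(w):=\int(R_w\Phi)\,\overline P\,d\sigma,\qquad w\in\C .
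\]
The inequality $|R_w\Phi(z)|\leq|\Phi(z)|+2\max_{|\zeta-w|\leq1}|\Phi(\zeta)|$ shows that $f$ is entire and of finite order. Combined with Lemma \ref{liouville}(a), it also shows that $f$ grows at most polynomially along every ray in the interior of $S$. Along a ray outside $S$,
\[
f(w)=\int\frac{\Phi(z)\overline{P(z)}}{z-w}\,d\sigma(z)-\Phi(w)c(w)=O(1/|w|).
\]
This covers all rays but two. Hence $f$ is a polynomial, and in fact $f\equiv0$.

Since $P$ was arbitrary, $z^{N+1}F=R_0\Phi$ agrees $\sigma$-almost everywhere, and therefore everywhere, with an element of $X\subset\Hs_J$. We may assume that $F\neq0$. Take $q_j\to z^{N+1}F$ with bounded norms in $L^2(\sigma_{r_j})$. By Hurwitz's theorem, $q_j$ has $N$ zeros tending to $0$. Dividing them out, we obtain polynomials that converge to $zF$ and have bounded norms in $L^2(\mu_{r_j})$. Thus $zF\in\Hs_K$, and Lemma \ref{limits}(c) finishes the proof.
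\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{corners} and of the ``if'' part of Theorem \ref{main}]
We keep the notation of Section \ref{aux}.

\emph{Choice of scale.} Since $\nu$ is an infinite measure, the polynomials in $L^2(\sigma)$ have degree less than $N$. Let $J_0$ be the kernel of the finite-dimensional space that they form, and let
\[
B:=\max_{|z|\leq1}\log\big(eC_0J_0(z,z)\big).
\]
Fix $n$ and let $r\to0$. Unit vectors of $\Pol_n$ in $L^2(\sigma_r)$ then have bounded coefficients, and their limits are polynomials of norm at most $1$ in $L^2(\sigma)$. Hence $\limsup_{r\to0}M_n(r)\leq B$. On the other hand, $M_n(r)\to\infty$ as $n\to\infty$ for fixed $r$, because $\D_r$ meets $\Omega$, where $K_n(\zeta,\zeta)\to\infty$ by Runge's theorem.

Let $k\geq0$ be the least integer with $M_n(2^{-k-1}r_0)\leq B+1$, and put $r_n:=2^{-k}r_0$. Then $r_n\to0$, and by Proposition \ref{doubling},
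\begin{equation}\label{normalization}
B+1<M_n(r_n)\leq C(B+1)
\end{equation}
for large $n$. By the same proposition and (\ref{twoscales}), for every fixed $i\geq0$ and all large $n$,
\[
u_{n,r_n}(z)\leq C^{i+1}(B+1)+2Ni,\qquad|z|\leq2^i .
\]
Therefore the kernels $J_{n,r_n}$ and $K_{n,r_n}$ form normal families. Consider any subsequence along which they converge, to $J$ and $K$, say. By the last inequality, every function in $\Hs_J$ has finite order.

Let $s$, or $s_\pm$, be given by Lemma \ref{meantype}. If $s=0$, or $s_+=s_-=0$, then $\Hs_J$ consists of polynomials, by Lemma \ref{liouville}(b). Since $\|F\|_\sigma\leq\|F\|_J$, this would give $J(z,z)\leq J_0(z,z)$, contrary to (\ref{normalization}). Thus $s>0$ in the sector case, and $s_++s_->0$ in the line case.

\emph{The sector case.} We claim that $\Hs_K=PW_s(\nu)$, with equality of norms. By Lemmas \ref{limits}(a) and \ref{meantype}, $\Hs_K\subset PW_s(\nu)$ and $\|F\|_\nu\leq\|F\|_K$.

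For the converse, recall that the Mittag-Leffler function $E(z)=\sum_{k\geq0}z^k/\Gamma(1+k/\rho)$ is bounded on $S_\rho$ and is $O(e^{\Re(z^\rho)})$ on $V_\rho$. Put
\[
\chi(z):=\left(\frac{E(z)-1}{E'(0)z}\right)^{N+2}.
\]
Let $F\in PW_{s'}(\nu)$, with $s'<s$. If $s'+(N+2)\epsilon^\rho<s$, then $F(z)\chi(\epsilon z)$ satisfies the hypotheses of Lemma \ref{member}, by Lemma \ref{meantype}. As $\epsilon\to0$, these functions converge to $F$ pointwise and in $L^2(\nu)$. Hence $F\in\Hs_K$ and $\|F\|_K\leq\|F\|_\nu$. Finally, if $F\in PW_s(\nu)$ and $t<1$, then $F(tz)$ belongs to $PW_{t^\rho s}(\nu)$ and has norm $t^{-d/2}\|F\|_\nu$. Letting $t\to1$ proves the claim.

With $t=s^{1/\rho}$, the map $F\mapsto t^{d/2}F(tz)$ is an isometry of $PW_1(\nu)$ onto $PW_s(\nu)$. So $PW_1(\nu)$ is a Hilbert space with a kernel $K_\nu$, and
\begin{equation}\label{sectorlimit}
K(z,w)=t^dK_\nu(tz,tw).
\end{equation}
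We have $K_\nu(0,0)>0$ because $\chi(\epsilon z)\in PW_1(\nu)$ for small $\epsilon$. Now define, for all $n$,
\[
\tau_n:=r_n^{-1}\big(K_{n,r_n}(0,0)/K_\nu(0,0)\big)^{1/d}.
\]
Along our subsequence, $\tau_nr_n\to t$ and $\mu(\D_{1/\tau_n})/\mu(\D_{r_n})\to t^{-d}$. By (\ref{sectorlimit}), the conclusion of Theorem \ref{corners} holds along it. Every subsequence contains one of this kind, so Theorem \ref{corners} is proved.

To find $K_{\nu_\beta}$ for $\beta>0$, we apply Theorem \ref{corners} at the point $1$ to the measure $(1-|z|^2)^{\beta-1}dA$ on $\D_1$. For this measure,
\[
K_n(z,w)=\sum_{k=0}^n\frac{\Gamma(k+\beta+1)}{k!\,\Gamma(\beta)}(z\overline w)^k,\qquad
\frac{K_n(1+z/n,1+w/n)}{n^{\beta+1}}\to\frac{\mathbb K_\beta(z,w)}{(\beta+1)\Gamma(\beta)},
\]
and the mass of $|z-1|<1/n$ is asymptotic to
\[
\frac{2^{\beta-1}}{\pi(\beta+1)n^{\beta+1}}\int_{-\pi/2}^{\pi/2}\cos^{\beta-1}\vartheta\,d\vartheta .
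\]
The scale in Theorem \ref{corners} must be asymptotic to $n$, since $\log K_{\nu_\beta}(x,x)$ and $\log\mathbb K_\beta(x,x)$ are both asymptotic to $2x$ as $x\to+\infty$. (For $K_{\nu_\beta}$, the upper bound comes from Lemma \ref{meantype}, and the lower bound from the function $\chi(z/(N+2))$.) The duplication formula then gives $K_{\nu_\beta}=\mathbb K_\beta/\big(4\Gamma(\frac{\beta+3}2)^2\big)$. This proves (\ref{universal}) and (\ref{scale}) for $\beta>0$.

\emph{The line case.} Here $d\nu_0=dy/2$. Write $\widehat f(z):=\int f(t)e^{tz}dt$, so that $\|\widehat f\,\|^2_{\nu_0}=\pi\int|f|^2dt$. By Lemma \ref{meantype} and the Phragm\'en--Lindel\"of principle, every $F\in\Hs_K$ is of exponential type. By the Paley--Wiener theorem, $F=\widehat f$ with $f\in L^2(-s_-,s_+)$. Conversely, if $f\in C_c^\infty(-s_-,s_+)$, then $\widehat f$ satisfies the hypotheses of Lemma \ref{member}. Such $f$ are dense in $L^2(-s_-,s_+)$, and so
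\begin{equation}\label{linelimit}
K(z,w)=\frac1\pi\int_{-s_-}^{s_+}e^{t(z+\overline w)}dt .
\end{equation}
Define $\tau_n:=\pi K_{n,r_n}(0,0)/r_n$, and let $k_n(z,w)$ be the left-hand side of (\ref{universal}). Along our subsequence, $\tau_nr_n\to s_++s_-$, the limit (\ref{scale}) holds, and
\[
k_n(z,w)\to e^{-\theta(z+\overline w)}\mathbb K_0(z,w),\qquad\theta:=\frac{s_-}{s_++s_-}.
\]
Let $\theta_n$ be the point of $[0,1]$ nearest to $\frac12-\Re\,\partial_zk_n(0,0)$. Then $\theta_n\to\theta$ along the subsequence. As before, it follows that $e^{\theta_n(z+\overline w)}k_n\to\mathbb K_0$ along the full sequence.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{main}]
Suppose that $\mu$ is $\beta$-universal at $0$. We first show that $\tau_{n+1}/\tau_n$ is bounded above. Otherwise, along a subsequence, $K_n(z/\tau_{n+1},w/\tau_{n+1})/K_{n+1}(0,0)$ tends to a constant. Since $K_{n+1}-K_n$ has rank one, $\mathbb K_\beta$ would then have rank at most two, which is false.

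Let $r_j\to0$. For each integer $m\geq1$, let $n(j,m)$ be the least $n$ with $\tau_nr_j\geq m$, so that $m\leq\tau_{n(j,m)}r_j\leq Cm$ for large $j$. Put
\[
\lambda_{j,m}(E):=K_{n(j,m)}(0,0)\,\mu(r_jE).
\]
With $n=n(j,m)$, the kernel of $\Pol_n$ in $L^2(\lambda_{j,m})$ is $k_{j,m}(z,w)=K_n(r_jz,r_jw)/K_n(0,0)$. After passing to a diagonal subsequence, we have for every $m$ that
\[
k_{j,m}(z,w)\to c_m\int_{I_m}|t|^\beta e^{t(z+\overline w)}dt .
\]
Here $c_m>0$, and $I_m$ is an open interval of length at least $m$ whose closure contains $0$. If $\beta>0$, its left endpoint is $0$. The limit space consists of the functions $\widehat f$ with $f$ supported on $\overline{I}_m$ and with finite squared norm $c_m^{-1}\int|f|^2|t|^{-\beta}dt$. Since $n(j,m)$ is nondecreasing in $m$, and the measures $\lambda_{j,m}$ differ only by scalar factors, the spaces will turn out to be nested once we control these factors.

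The identity $\int|k_{j,m}(z,w)|^2d\lambda_{j,m}(z)=k_{j,m}(w,w)$ shows that for fixed $m$, the measures $\lambda_{j,m}$ are uniformly bounded near each point $w$. We may therefore assume that $\lambda_{j,m}\to\lambda_m$. Lemma \ref{limits}(c) and Plancherel's theorem give
\begin{equation}\label{sampling}
\int|\widehat f\,|^2d\lambda_m=c_m^{-1}\int|f|^2|t|^{-\beta}dt=c_m'\int|\widehat f\,|^2d\nu_\beta,\qquad f\in C_c^\infty(I_m),
\end{equation}
with $c'_m>0$. In particular $\lambda_m\neq0$. Hence the scalar factors relating $\lambda_{j,m}$ to $\lambda_{j,1}$ have finite positive limits, and $\lambda_m$ is a positive multiple of $\lambda:=\lambda_1$. By Lemma \ref{limits}(a), the limit spaces increase with $m$, and so do the intervals $I_m$. Their union contains $(0,\infty)$, or, if $\beta=0$, possibly $(-\infty,0)$ instead. The second case reduces to the first by $z\mapsto-z$. Thus (\ref{sampling}) gives a single constant $c>0$ with
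\[
\int|\widehat f\,|^2d\lambda=c\int|\widehat f\,|^2d\nu_\beta,\qquad f\in C_c^\infty(0,\infty).
\]

These functions $F=\widehat f$ have no common zeros, and their class is invariant under multiplication by $e^{az}$, $a\geq0$. By polarization,
\[
\int e^{az+b\overline z}|F|^2d\lambda=c\int e^{az+b\overline z}|F|^2d\nu_\beta,\qquad a,b\geq0 .
\]
Letting $a=b\to\infty$ shows that $\lambda$ is supported on $\Re z\leq0$. There the functions $e^{az+b\overline z}$ are bounded and continuous, separate points, and form a family closed under products and conjugation. By the monotone class theorem, $|F|^2\lambda=c|F|^2\nu_\beta$, and so $\lambda=c\nu_\beta$. Therefore $\mu_{r_j}=\lambda_{j,1}/\lambda_{j,1}(\D_1)\to\nu_\beta$ along our subsequence. Since the sequence $r_j$ was arbitrary, $\mu_r\to\nu_\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{domains} and \ref{curves}]
We take $\xi=0$ and $\nn=1$.

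In Theorem \ref{domains}(a), the right half-plane is void, with bisector in $\Omega$ near $0$, and the left half-plane is solid. So (B) holds. By dominated convergence, $\mu_r\to\nu_1$ and $\mu(\D_r)\sim W(\xi)r^2/2$. The assertion follows from Theorem \ref{main}, the limit in (\ref{scale}) being $1/4$.

In Theorem \ref{curves}(a), at almost every $\xi$ the arclength parametrization has a derivative of modulus $1$, $\xi$ is a Lebesgue point of $W$, and $\mu_s$ has density zero. Both half-planes are then void, and the bisector of at least one of them lies near $0$ in the unbounded component of $\C\setminus L$. If $W(\xi)>0$, then $\mu_r\to\nu_0$ and $\mu(\D_r)\sim2W(\xi)r$. Theorem \ref{main} applies again, the limit in (\ref{scale}) being $1/\pi$.

We turn to the parts (b). Let $g:=\log|\phi|$ outside $\overline G$, and $g:=0$ on $\overline G$. By McMillan's theorems \cite[Chapter 6]{Pom}, for almost every tangent point $\xi$ the map $\phi^{-1}$ has a finite nonzero angular derivative at $\phi(\xi)$. For such $\xi$, with $a:=|\phi'(\xi)|$,
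\begin{equation}\label{angular}
g(tz)/t\to a\,\Re z\quad\text{as }t\to0^+,\text{ locally uniformly on }\Re z>0 .
\end{equation}
Let $r_n$ be as in the proof of Theorem \ref{corners}. Take any subsequence along which $J_{n,r_n}\to J$, $K_{n,r_n}\to K$, and $nr_n\to b\in[0,\infty]$. In the case of a domain, write $s_+:=s$ and $s_-:=0$. In both cases, $\tau_nr_n\to s_++s_->0$, and by (\ref{sectorlimit}) and (\ref{linelimit}),
\begin{equation}\label{Kgrowth}
x^{-1}\log K(\pm x,\pm x)\to2s_\pm\quad\text{as }x\to+\infty .
\end{equation}
We shall prove that $s_+=ab$ and $s_-=0$. This gives $\tau_n/n\to a$ and, for curves, $\theta_n\to0$. Together with the parts (a), it yields every assertion except (\ref{mean}).

\emph{The inequality $s_+\geq ab$.} We may assume that $b>0$, so that $\mu(\D_{r_n})\geq cn^{-N}$. For every $\eta\in(1,2)$, the $n$th Faber polynomial of $\overline G$ is $O(\eta^n)$ on $\overline G$, and equals $\phi^n+O(\eta^n)$ on $|\phi|=2$. Hence $u_{n,r_n}(\zeta/r_n)\geq2n\log2-o(n)$ uniformly on $|\phi(\zeta)|=2$. Apply Lemma \ref{barrier} with $\psi=\phi^{-1}$ and $w=\phi(r_nx)$, where $x>1/a$. By (\ref{angular}), we get in the limit
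\[
\log\big(eC_0J(x,x)\big)\geq2b(ax-1)-256\log(ax).
\]
So $b<\infty$, and $s_+\geq ab$ by Lemma \ref{meantype}.

\emph{The upper bounds for a curve.} For $p\in\Pol_n$, apply Cauchy's formula to $p$ inside $L$ and to $p/\phi^{n+1}$ outside $L$. The Cauchy--Schwarz inequality gives
\[
K_n(\zeta,\zeta)\leq\frac{e^{2(n+1)g(\zeta)}}{4\pi^2}\int_L\frac{|dz|}{W(z)|z-\zeta|^2},\qquad\zeta\notin L .
\]
For almost every $\xi$, we have $\int_{L\cap\D_r}|dz|/W=O(r)$. Moreover, $|z-\zeta|\geq c(|z|+|\zeta|)$ for $z\in L$ and small real $\zeta$. For such $\zeta$, the integral is therefore $O(1/|\zeta|)$. Taking $\zeta=\pm r_nx$ with $x>0$, we obtain $K(x,x)\leq Ce^{2abx}/x$ and $K(-x,-x)\leq C/x$. By (\ref{Kgrowth}), $s_+\leq ab$ and $s_-=0$.

\emph{The upper bound for a domain.} For each open disk $D\subset G$ with rational center $z_0$ and rational radius, let $G_D$ be the union of all convex open subsets of $G$ that contain $D$. This set is bounded and starlike with respect to every point of $D$, so it is a Lipschitz Jordan domain. Every tangent point of $L$ lies on the boundary of one of these countably many domains. Discarding a null set, we may assume that $\xi=0$ is a tangent point of some $\partial G_D$ at which the exterior conformal map $\phi_1$ of $G_D$ has a finite nonzero angular derivative. Since $G_D\subset G$, the two outer normals agree, and $\Re z_0<0$. Thus (\ref{angular}) also holds for the Green function $g_1$ of the exterior of $G_D$, with some constant $a_1>0$ in place of $a$.

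Let $p\in\Pol_n$ have norm $1$ in $L^2(\mu)$. For $\zeta\in G_D$, the disk $(1-1/n)\zeta+D/n$ lies in $G$. By the mean value inequality, there is $c_1>0$ such that
\[
q(\zeta):=c_1n^{-1}p\big((1-1/n)\zeta+z_0/n\big)
\]
has modulus at most $1$ on $G_D$. Let $v:=n^{-1}\log^+|q|$. The Bernstein--Walsh inequality gives
\[
v\leq g_1\ \text{ in }\C,\qquad v\leq g+\epsilon_n\ \text{ in }\D_1,
\]
where $\epsilon_n\to0$ does not depend on $p$. For the second bound, we use the uniform continuity of $g$ and the estimate $\max_{\overline G}|p|\leq e^{o(n)}$. The latter follows by applying the Bernstein--Walsh inequality to closed Jordan domains exhausting $G$, whose Green functions tend to $0$ uniformly on $\overline G$.

Use $\omega:=\log(\phi_1(\zeta)/\phi_1(0))$ as a coordinate outside $G_D$, so that $g_1=\Re\omega$. Fix a small $\epsilon>0$. By (\ref{angular}) for $g$ and $g_1$, there is a small $\delta>0$ such that for all large $n$,
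\[
v\leq(a/a_1+\epsilon)\Re\omega\qquad\text{for }|\omega|=\delta,\ |\arg\omega|\leq\pi/2-\epsilon .
\]
On the rest of the semicircle, $v\leq\Re\omega\leq\epsilon\delta$, and $v=0$ on the diameter. The harmonic measure of the semicircle in the half-disk is at most $C\delta^{-1}\Re\omega$ for $|\omega|\leq\delta/2$, with $C$ absolute. Since $v$ is subharmonic, it follows that
\[
v\leq(a/a_1+C\epsilon)\,g_1\qquad\text{for }|\omega|\leq\delta/2 .
\]
For $x>0$, we have $p(r_nx)=nq(\zeta_n)/c_1$, where $n\zeta_n\to bx-z_0$, a point of the right half-plane. Hence $ng_1(\zeta_n)\to a_1(bx-\Re z_0)$. Take the supremum over $p$, multiply by $\mu(\D_{r_n})\leq Cr_n^2$, and let first $n\to\infty$ and then $\epsilon\to0$. We obtain
\[
K(x,x)\leq Cb^2e^{2a(bx-\Re z_0)},\qquad x>0 .
\]
By (\ref{Kgrowth}), $s_+\leq ab$, as required.

\emph{Proof of (\ref{mean}).} By what we have shown, for $0<t\leq1$,
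\[
\frac{K_{\lfloor tn\rfloor}(z/(an),w/(an))}{K_n(0,0)}\to2\int_0^tye^{y(z+\overline w)}dy .
\]
The complex measures on $[0,1]$ that place the mass $p_k(z/(an))\overline{p_k(w/(an))}/K_n(0,0)$ at $k/n$ have bounded total variation, by the Cauchy--Schwarz inequality. They therefore converge weakly to $2ye^{y(z+\overline w)}dy$. Divide the sum in (\ref{mean}) by $K_n(0,0)$ and expand the square. Up to sign, each of the four resulting sums tends to $2\int_0^1ye^{2y\Re z}dy$, and the signs cancel.
\end{proof}

\end{document}
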